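\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}[pro]{Theorem}
\newtheorem{lema}[pro]{Lemma}
\newtheorem{coro}[pro]{Corollary}
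\theoremstyle{definition}
\newtheorem{rema}[pro]{Remark}
\numberwithin{equation}{section}

\title[Black holes with exactly two Killing fields]{Stationary vacuum black holes with exactly two Killing fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Reall's conjecture that there are stationary, asymptotically flat vacuum black holes of dimension $D>4$ with only two independent Killing fields. Examples are constructed for $D=2q+1$ whenever $q\geq3$ is a prime power, in particular for $D=7,9,11$. In every odd dimension $D\geq7$ we also obtain vacuum black holes with spherical horizon outside the Myers--Perry family. The solutions bifurcate from Myers--Perry metrics with equal angular momenta, at infinitely many values of the rotation parameter. The proof rests on the block structure of the Lichnerowicz Laplacian of the near-horizon geometry, whose oscillating solutions are parametrised by eigenfunctions of the basic Laplacian of the Hopf foliation.
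\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background from black hole theory}
In this paper a \emph{regular black hole} of dimension $D$ is a real analytic, Ricci flat Lorentzian manifold containing an \emph{exterior region} $\R\times(1,\infty)\times S^{D-2}$, with coordinates $t,r$ on the first two factors, such that
\begin{itemize}
\item $\partial_t$ is a Killing field, and the metric differs from the Minkowski metric by $O(r^{3-D})$, with the corresponding decay of derivatives
\item the exterior region is globally hyperbolic and is the domain of outer communications
\item its boundary is a bifurcate Killing horizon with bifurcation surface $S^{D-2}$.
\end{itemize}
Its \emph{Killing algebra} is the Lie algebra of all Killing fields of the exterior region.

Hawking's rigidity theorem was extended to all dimensions by Hollands, Ishibashi and Wald \cite{HIW} and by Moncrief and Isenberg \cite{MI}. An analytic, rotating, stationary vacuum black hole with non-degenerate horizon has at least one rotational Killing field in addition to $\partial_t$. For $D>4$ the known exact solutions, such as the Myers--Perry metrics \cite{MP} and the black ring \cite{ER}, have more symmetry than this: they admit $\lfloor\frac{D-1}{2}\rfloor$ commuting rotations. Reall \cite{Re} conjectured that the vacuum equations in dimension $D>4$ have stationary, asymptotically flat black hole solutions with exactly two commuting Killing fields. In other words, the rigidity theorem should be sharp.

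There is substantial evidence for the conjecture. Helical black rings with a single rotational symmetry were found in a long wavelength approximation in \cite{EHNO}. Dias, Figueras, Monteiro, Reall and Santos \cite{DFMRS} numerically found a stationary solution of the linearised equations on a nine dimensional Myers--Perry metric with equal angular momenta. They proposed that it is tangent to a family with the required symmetry. Non-linear deformations of singly spinning Myers--Perry metrics, which keep all rotational symmetries, were computed numerically in \cite{DSW,EFM}. Exact near-horizon geometries with little symmetry appear in \cite{KL}; these are not asymptotically flat. We are not aware of an earlier existence proof in any dimension.

\subsection{Background from deformation theory}
Our starting point is the method by which Nagy and Semmelmann \cite{NS} determine the infinitesimal deformations and the destabilising directions of the second Einstein metric on a $3$-Sasaki $7$-manifold. They write the deformation operator in block form along the canonical foliation and discard most blocks by eigenvalue estimates. What remains is the image of certain eigenspaces of the scalar basic Laplacian under an explicit differential operator.

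We apply this method to the Hopf foliation of the Sasaki manifold $S^{2N+1}$. Throughout the paper
$$N\geq2,\qquad q=N+1,\qquad n=2N+1,\qquad D=2N+3.$$
The basic Laplacian is the Laplacian of $\CP^N$. Its eigenvalues are $4k(k+N)$ with $k\geq0$, and we write $\cH_k$ for the eigenspaces. The Myers--Perry metrics with equal angular momenta form, up to scale, a family $\bg_a$ with $0\leq a<a_e:=\sqrt{N/q}$, invariant under $\R\times U(q)$. As $a\to a_e$ they develop a long throat, modelled on a circle bundle over the product of a hyperbolic plane with $\CP^N$. We show that the solutions of the Lichnerowicz equation which oscillate along the throat are parametrised by the spaces $\cH_k$ with $k$ in the interval
\begin{equation}\label{IN}
I_N:=\{k\in\R:\ 8(k-1)(N+1-k)>N(N+1)\}.
\end{equation}
This condition was first found by Durkee and Reall \cite{DR}, from a decoupled equation for the Weyl tensor, as a criterion for linear instability. The link between such criteria and instability was established by Hollands and Ishibashi \cite{HI}. The non-linear problem needs more information: all blocks of the gauge fixed operator, with multiplicities and relative signs. The block structure supplies it.

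\subsection{Main results}
\begin{teo}\label{main1}
Let $q\geq3$ be a prime power. In dimension $D=2q+1$ there exist regular black holes whose Killing algebra is two dimensional. It is spanned by $\partial_t$ and the generator of a free circle action.
\end{teo}

This proves Reall's conjecture, with examples in the dimensions $7,9,11,15,17,19,23,\ldots$ The same construction shows that horizon topology and maximal abelian symmetry do not characterise the Myers--Perry metrics.

\begin{teo}\label{main2}
In every odd dimension $D\geq7$ there exist regular black holes which are invariant under $\R\times U(1)^{(D-1)/2}$ and are not isometric to any Myers--Perry metric.
\end{teo}

Both statements follow from a bifurcation theorem with prescribed symmetry. Below $\xi$ is the Reeb field of $S^n$. The group $PU(q)$ acts on $\xi$-invariant tensors.

\begin{teo}\label{main3}
Let $\Gamma\subseteq PU(q)$ be a closed subgroup such that $\cH_k^\Gamma\neq0$ for some integer $k\in I_N$. Then there is a sequence $a_j\nearrow a_e$ with the following properties.
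\begin{itemize}
\item[(i)] From each $\bg_{a_j}$ there issues a continuous curve of regular black holes which are invariant under $\partial_t$, $\xi$ and $\Gamma$.
\item[(ii)] Apart from $\bg_{a_j}$, each metric on this curve has Killing algebra $\R\partial_t\oplus\R\xi\oplus\mathfrak s$, where $\mathfrak s$ is a proper $\Gamma$-invariant subalgebra of $\su(q)$ containing the Lie algebra of $\Gamma$.
\end{itemize}
\end{teo}

\begin{rema}
We do not obtain black holes with exactly two Killing fields in every dimension $D>4$. The method does not apply to $D=5$, where \eqref{IN} is empty, nor to even $D$. The assumption that $q$ is a prime power is used only to find a finite group $\Gamma$ which normalises no non-zero proper subalgebra of $\su(q)$.
\end{rema}

\subsection{Outline of the paper}
Section \ref{prel} recasts the stationary vacuum equations as an elliptic system on a manifold without boundary. Section \ref{van} contains three vanishing results. They deal with the gauge, with the static metric $\bg_0$ and with $U(q)$-invariant deformations. The block structure in the throat is determined in section \ref{blocks}. In section \ref{index} we deduce that the relative Morse index of the Einstein--Hilbert action is unbounded as $a\to a_e$. Each jump of this index produces new solutions, which gives Theorem \ref{main3} in section \ref{bif}. The groups needed for Theorems \ref{main1} and \ref{main2} are described in section \ref{groups}.

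\section{Preliminaries}\label{prel}
\subsection{The Myers--Perry metrics}
The round metric on $S^n\subset\C^q$ is $\eta^2+g_{FS}$, where $\eta(\xi)=1$, $\dd\eta=2\omega_{FS}$ and $\Ric^{g_{FS}}=2q\,g_{FS}$. We place the horizon at $r=1$. In the form given in \cite{KLR},
\begin{equation}\label{MP}
\bg_a=-f^2\dd t^2+G^{-1}\dd r^2+H^2(\eta-\Omega\,\dd t)^2+r^2g_{FS},
\end{equation}
where, with $m=(1-a^2)^{-1}$ and $X=ma^2r^{-2q}$,
$$G=1-mr^{-2N}+X,\qquad H^2=r^2(1+X),\qquad f^2=\frac{G}{1+X},\qquad\Omega=\frac{ma\,r^{-2q}}{1+X}.$$
For $0\leq a<a_e$ and $r\geq1$ we have $0\leq X<N$, and $f$ increases from $0$ to $1$. The horizon is generated by $\partial_t+a\xi$ and has surface gravity $\kappa=(N-qa^2)/\sqrt{1-a^2}$.

\subsection{The complex section}
Let $M=\R^2\times S^n$ and $Z=\R^2\times\CP^N$. Let $(\varrho,\tau)$ be polar coordinates on $\R^2$ and put $r^2=1+\varrho^2$. In coordinates rotating with the horizon $\eta$ is replaced by $\eta+a\,\dd t$. The substitution $\dd t=\ii\kappa^{-1}\dd\tau$ then turns $\bg_a$ into
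\begin{equation}\label{ga}
\begin{split}
g_a&=\hat g_a+H^2\theta^2,\qquad\theta=\eta+\ii\kappa^{-1}(a-\Omega)\dd\tau,\\
\hat g_a&=G^{-1}\dd r^2+\kappa^{-2}f^2\dd\tau^2+r^2g_{FS}.
\end{split}
\end{equation}
Here $\hat g_a$ is an analytic Riemannian metric on $Z$, and $g_a$ is a complex valued Ricci flat metric on $M$. This is the quasi-Euclidean section of \cite{BMY}; see \cite{AKW} for a related elliptic formulation.

We call a complex tensor $h$ on $M$ \emph{admissible} if it is invariant under $\partial_\tau$ and $\xi$, and the reflection $\tau\mapsto-\tau$ maps it to $\bar h$. Reversing the substitution turns $h$ into a real tensor on the exterior region, invariant under $\partial_t$ and $\xi$. The substitution is linear and no component depends on $\tau$, so it commutes with taking curvature.

Replacing $\theta$ by $\eta$ turns $g_a$ into a Riemannian metric $g_a^0$, with connection $\nabla^0$ and norm $|\cdot|$. Integrals over $M$ are taken with its volume form. We identify the tensors of all the metrics $g_a,g^0_a$ by matching the orthonormal frames displayed in \eqref{ga}. An admissible tensor then splits as $h=h_++\ii h_-$, where $h_+$ is real and even in $\tau$ and $h_-$ is real and odd. The bilinear product induced by $g_a$ is
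\begin{equation}\label{sign}
\la h,h\ra=|h_+|^2-|h_-|^2.
\end{equation}
We write $\dd\theta=F+\ii F'$, so that $F=2\omega_{FS}$ and $F'$ is a multiple of the area form of $\R^2$, with
\begin{equation}\label{flux}
|F|^2=4Nr^{-4},\qquad H|F'|=2q\,\Omega .
\end{equation}

\subsection{The Lichnerowicz Laplacian}
Let $C^{j,\alpha}_\beta$ be the weighted H\"older space of admissible tensors which decay like $r^{-\beta}$, each derivative gaining a power of $r^{-1}$. We fix
$$\delta:=N+\tfrac12,\qquad\text{so that}\quad 0<\delta-1<\delta+1<2N .$$
The Lichnerowicz Laplacian of $g_a$ is $\Delta_L=\nabla^\star\nabla-2\mathring R$ and its Bianchi operator is $\sB h=-\dv h+\frac12\dd\tr h$. Since $g_a$ is Ricci flat we have, see \cite{Be},
\begin{equation}\label{comm}
\tr\Delta_L=\Delta\tr,\quad\sB\Delta_L=\Delta\sB,\quad\sB(\cL_Kg_a)=\Delta K^\flat,\quad2\Ric'(h)=\Delta_Lh-\cL_{(\sB h)^\sharp}g_a.
\end{equation}

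\begin{lema}\label{fred}
Let $0<\beta<2N$. The operator $\Delta$ on functions and $1$-forms and the operator $\Delta_L$ are Fredholm of index $0$ from $C^{j+2,\alpha}_\beta$ to $C^{j,\alpha}_{\beta+2}$. They depend analytically on $a$, and their kernels do not depend on $\beta$. The same holds on tensors invariant under a closed subgroup of $PU(q)$.
\end{lema}
\begin{proof}
On the end of $M$ admissible tensors are vector valued functions on $\R^{2q}$, and $(\nabla^0)^\star\nabla^0$ is asymptotic to the flat Laplacian. It is therefore an isomorphism in the stated range, by the maximum principle and the weighted theory in \cite[Section 1]{Ba}. On $\xi$-invariant tensors $\nabla-\nabla^0$ is algebraic and linear in $HF'$. Both $HF'$ and the curvature of $g_a$ are $O(r^{-2q})$. So our operators differ from $(\nabla^0)^\star\nabla^0$ by compact terms, which also improve decay.
\end{proof}

From now on $\ker\Delta_L$ refers to these spaces. In the next two lemmas $g=g_a+h$, where $h$ is smooth and small in $C^{3,\alpha}_\delta$, and $\bg$ is the corresponding Lorentzian metric.

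\begin{lema}\label{vf}
Let $K$ be a vector field on the exterior region such that $\cL_K\bg$ corresponds to a smooth tensor in $C^{2,\alpha}_\delta$.
\begin{itemize}
\item[(i)] There is a Killing field $K_0$ of Minkowski space with $K-K_0=O(r^{1-\delta})$ and $\partial(K-K_0)=O(r^{-\delta})$. If $K$ is Killing and $K_0=0$ then $K=0$.
\item[(ii)] If $K$ commutes with $\partial_t$ and $\xi$, then $K_0\in\R\partial_t\oplus\uu(q)$ and $K-K_0$ corresponds to an element of $C^{2,\alpha}_{\delta-1}$.
\end{itemize}
\end{lema}
\begin{proof}
We use the identity $\nabla^2K=R*K+\nabla(\cL_K\bg)$, written schematically. Part (i) follows by integrating it along rays, as in \cite[Section 2]{BC}; that argument works in any dimension. In (ii) the field $K_0$ commutes with $\xi$, and the centraliser of $\xi$ in the Poincar\'e algebra is $\R\partial_t\oplus\uu(q)$. Moreover $K$ defines an admissible vector field on $\{\varrho>0\}$. There the identity is a closed first order linear system for $(K,\nabla K)$, with coefficients which are smooth on $M$. Hence $(K,\nabla K)$ is bounded and Lipschitz near the codimension two set $\{\varrho=0\}$, and extends smoothly across it.
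\end{proof}

\begin{lema}\label{bh}
If $\Ric^g=0$ and $\sB h=0$ then $\bg$ extends to a regular black hole.
\end{lema}
\begin{proof}
The two equations give a quasilinear analytic system for $h$ on $Z$. Its symbol is close to that of the Laplacian of $\hat g_a$, so $h$ is analytic by \cite{Mo}. On the end the flat Laplacian of $h$ is $O(r^{-2\delta-2})$. Since $2\delta>2N$ this gives $h=O(r^{-2N})$.

Near $\varrho=0$ the rotation invariant tensor $g$ is a polynomial in $\dd\varrho^2+\varrho^2\dd\tau^2$, $\varrho\,\dd\varrho$ and $\ii\varrho^2\dd\tau$. Its coefficients are tensors on $S^n$ which are analytic in $\varrho^2$, and they are real by admissibility. With $U=\varrho e^{-\kappa t}$ and $V=\varrho e^{\kappa t}$ the three generators become $\dd U\dd V$ and $\frac12(U\dd V\pm V\dd U)$, while $\varrho^2=UV$. Thus $\bg$ extends analytically to $\{UV>-\epsilon\}\times S^n$. The Killing field $\partial_t+a\xi=\kappa(V\partial_V-U\partial_U)$ generates the bifurcate Killing horizon $\{UV=0\}$.

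Let $\dd y=G^{-1/2}\dd r$. As $h$ is uniformly small in an orthonormal frame, $t$ is a time function and causal curves satisfy $|\dd y|\leq2f|\dd t|$. The integral of $f^{-1}\dd y$ diverges at both ends, so the level sets of $t$ are Cauchy surfaces of the exterior region. The vector fields $\partial_t+\Omega\xi\pm\frac12f\partial_y$ are timelike, so every exterior point communicates with infinity in both time directions. No other point does, because the exterior region is bounded by the null hypersurfaces $U=0$ and $V=0$.
\end{proof}

\section{Vanishing results}\label{van}
\subsection{Harmonic $1$-forms}
Since \eqref{sign} is indefinite, the Bochner argument does not apply. We use the first eigenvalue of the basic Laplacian instead.

\begin{pro}\label{forms}
For $0\leq a<a_e$ the operator $\Delta$ in Lemma \ref{fred} is an isomorphism, on functions and on $1$-forms.
\end{pro}
\begin{proof}
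On admissible functions $\Delta$ is the Laplacian of $g_a^0$, so the maximum principle applies. Let $\zeta$ be a $1$-form in the kernel. Then $\dd^\star\zeta$ is harmonic, hence zero, and $\dd^\star\dd\zeta=0$. Write $\zeta=\alpha+\ii\alpha'+\phi\theta$, where $\phi$ is real, $\alpha$ is a real form on $Z$ without $\dd\tau$ component, and $\alpha'$ is a real multiple of $\dd\tau$. Pairing the equation with $\zeta$ gives
\begin{equation}\label{maxw}
\int_M\Big(|\dd\alpha+\phi F|^2-|\dd\alpha'+\phi F'|^2+H^{-2}|\dd\phi|^2\Big)=0 .
\end{equation}
Pairing it with $\alpha'$ shows that $\dd\alpha'+\phi F'$ is $L^2$-orthogonal to $\dd\alpha'$. Thus $\int|\dd\alpha'+\phi F'|^2\leq\int\phi^2|F'|^2$.

Now work on one copy of $\CP^N$ and let $\phi_0$ be the part of $\phi$ with mean zero. As $\dd^\star(\phi\,\omega_{FS})=\pm J\dd\phi$, the exact part of $\phi\,\omega_{FS}$ has the same $L^2$-norm as $\phi_0$ with respect to $g_{FS}$. Keeping only the components tangent to $\CP^N$ we obtain
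$$\int_{\CP^N}|\dd\alpha+\phi F|^2\geq\int_{\CP^N}\big(\phi^2|F|^2-4r^{-4}\phi_0^2\big).$$
The tangential part of $H^{-2}|\dd\phi|^2$ has integral at least $4qH^{-2}r^{-2}\int\phi_0^2$. This absorbs the negative term, since $H^2\leq qr^2$. So \eqref{maxw} yields
\begin{equation}\label{maxw2}
\int_M\Big(H^{-2}(\partial_y\phi)^2+(|F|^2-|F'|^2)\phi^2\Big)\leq0 .
\end{equation}
The Killing form $\xi^\flat=H^2\theta$ satisfies $\dd^\star\dd\xi^\flat=0$. The $\theta$-component of this says that $H^2$ solves the Euler--Lagrange equation of the integral in \eqref{maxw2}. That integral therefore equals $\int H^2(\partial_y(\phi/H^2))^2$. As $\phi/H^2$ tends to zero at infinity, $\phi=0$. It follows that $\dd\alpha'=0$ and $\dd\alpha=0$. Hence $\zeta$ is the differential of a decaying harmonic function, and vanishes.
\end{proof}

\begin{coro}\label{gauge}
Every $h\in\ker\Delta_L$ is trace and divergence free and satisfies $\Ric'(h)=0$. If $h=\cL_K\bg_a$ on the exterior region, with $[\partial_t,K]=0$, then $h=0$.
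\end{coro}
\begin{proof}
The first claim follows from \eqref{comm} and Proposition \ref{forms}. For the second, average $K$ over the flow of $\xi$ and apply Lemma \ref{vf}(ii). As $K_0$ is a Killing field of $\bg_a$ we get $\Delta(K-K_0)^\flat=\sB h=0$. Thus $K=K_0$.
\end{proof}

\subsection{The static metric}
The next result is a linearised uniqueness theorem for the Schwarzschild metric, compare \cite{IK}. We include a short proof, based on an identity which goes back to Israel \cite{Is}.

\begin{pro}\label{static}
For $a=0$ we have $\ker\Delta_L=0$.
\end{pro}
\begin{proof}
Write $\bg_0=-f^2\dd t^2+\gamma$. The parts of $h\in\ker\Delta_L$ which are even and odd in $t$ can be treated separately. By Corollary \ref{gauge} it suffices to show that both are Lie derivatives.

The odd part is $2f^2\dd t\,\vartheta$, where $\vartheta$ is a $1$-form on a time slice which is smooth up to the horizon. The linearised equation is $\dd^\star(f^3\dd\vartheta)=0$. Integration by parts gives $\dd\vartheta=0$. So $\vartheta=\dd\chi$, and the odd part is $-\cL_{\chi\partial_t}\bg_0$.

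In the even part consider first the component $r^2S$, where $S(r)$ is a trace and divergence free tensor on the round sphere. It decouples and satisfies
$$-r^{-n}(r^nGS')'+r^{-2}(\nabla^\star\nabla+2)S=0,$$
so it vanishes. After adding a Lie derivative we may assume that the variation leaves $f$ unchanged and preserves the form $\gamma=\rho^2\dd f^2+\gamma_f$. We denote variations by a dot. Let $A$ be the second fundamental form of the level sets of $f$, with trace free part $A_0$. The static equations are $\Delta f=0$ and $f\Ric^\gamma=\Hess f$. The first gives $\tr A=\rho^{-2}\partial_f\rho$. In terms of $v=\rho^{(1-n)/n}$ the traced Riccati equation becomes
$$f\,\partial_f(f^{-1}\partial_fv)=\tfrac{n-1}{n}\rho^{1/n}\big(\rho|A_0|^2-\Delta^{\gamma_f}\rho\big).$$
For $\bg_0$ we have $A_0=0$ and $v=c(1-f^2)$ with $c$ constant. Hence
$$f\,\partial_f(f^{-1}\partial_f\dot v)=\rho^2\Delta^{\gamma_f}\dot v .$$
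In the original gauge $\dot v$ is the variation of $|\nabla f|^{(n-1)/n}-c(1-f^2)$. It tends to zero at infinity. It also vanishes at the horizon, since a variation which is smooth on $M$ does not change the surface gravity. By the maximum principle $\dot v=0$.

Thus $\rho$ and $\tr A$ have zero variation. The Codazzi equation shows that $\dot A_0$ is divergence free, so $\partial_f(r^{-2}\dot\gamma_f)=2\rho r^{-2}\dot A_0$ is trace and divergence free. Components of this type vanish, so $r^{-2}\dot\gamma_f$ does not depend on $f$. By the Gauss equation it does not change the scalar curvature of $S^n$ to first order. Such a variation of the round metric, having no trace and divergence free component, is a Lie derivative.
\end{proof}

\subsection{Invariant deformations}
\begin{pro}\label{inv}
For $0\leq a<a_e$ the space $\ker\Delta_L$ contains no non-zero $U(q)$-invariant tensor.
\end{pro}
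\begin{proof}
We may assume $a>0$. An invariant metric close to $\bg_a$ can be brought to the form
$$-e^{2\lambda}R^{1-n}\mu\,\dd t^2+R^{n-1}\mu^{-1}\dd R^2+R^2e^{-4Nb}(\eta-\Omega\,\dd t)^2+R^2e^{2b}g_{FS}.$$
The functions $\lambda,\mu,b,\Omega$ of $R$ are smooth up to the horizon $R=R_+$, where $\mu=0$. The vacuum equations state that $j=R^{n+2}e^{-4Nb-\lambda}\Omega'$ is constant and that
\begin{equation}\label{ode}
\lambda'=2NR\,b'^2,\qquad n(e^\lambda\mu)'=e^\lambda R^nW,\qquad4Nn(e^\lambda R\mu b')'=-e^\lambda R^n\partial_bW .
\end{equation}
Here $W=W_1-W_2-W_3$ with
$$W_1=4NqR^{-2}e^{-2b},\qquad W_2=2NR^{-2}e^{-4qb},\qquad W_3=\tfrac12j^2R^{-2n-2}e^{4Nb}.$$
Consider the two parameter family of all rescalings of the metrics $\bg_a$. With $z=a/\sqrt{1-a^2}$ we have $j/R_+^n=-2qz$, and the ratio of angular velocity to surface gravity is $z/(N-z^2)$. Hence $(R_+,j)$ are local coordinates on the family, and so are surface gravity and angular velocity.

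Let $h\in\ker\Delta_L$ be invariant. Subtract from it the tangent vector to the family which has the same variations of $R_+$ and $j$. Denote the resulting variation by a dot, and put $p=4NRb'$. By \eqref{ode} the function $e^\lambda(\dot\mu+p\mu\dot b)$ is constant. It vanishes at $R_+$, so $\dot\mu=-p\mu\dot b$. Eliminating $\lambda$ from the last equation in \eqref{ode} and linearising gives
\begin{equation}\label{master}
\begin{split}
&4Nn(e^\lambda R\mu\,\dot b')'=e^\lambda R^n\,\mathcal W\,\dot b,\\
&\mathcal W=(p-4q)^2W_2+(p+4N)^2W_3-(p-2)^2W_1 .
\end{split}
\end{equation}
For $\bg_a$ we have $e^{-2nb}=1+X$, and therefore
$$p=\frac{4NqX}{n+NX}\geq0,\qquad r^2W_1=n^2-1,\qquad r^2W_2\geq2N,\qquad(p+4N)^2W_3=\frac{2n^2p^2}{a^2}.$$
Since $r>a$ it follows that $r^2\mathcal W\geq2N(p-4q)^2+2n^2p^2-n^2(p-2)^2$. The last term is dominated by the second if $p\geq1$ and by the first if $p\leq1$. So $\mathcal W>0$.

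Multiplying \eqref{master} by $\dot b$ and integrating gives $\dot b=0$. Then $\dot\mu=0$, and $\dot\lambda,\dot\Omega$ are constant, hence zero by decay. Up to a Lie derivative, $h$ is thus tangent to the two parameter family. As $h$ is admissible it changes neither the surface gravity nor the angular velocity, so this tangent vector is zero. Corollary \ref{gauge} gives $h=0$.
\end{proof}

\section{Block structure in the throat}\label{blocks}
\subsection{The limit geometry}
Let $y$ be the distance from $\{\varrho=0\}$, and let $\ell(a)$ be its value at $r=2$. For $a=a_e$ the function $G$ has a double zero at $r=1$, with $G''(1)=4Nq$. Hence $\ell(a)\to\infty$ as $a\to a_e$.

\begin{lema}\label{throat}
Express the connection and the curvature of $g_a$ in the frame of \eqref{ga}.
\begin{itemize}
\item[(i)] The curvature is $O(r^{-2q})$ on $M$, and the connection coefficients are bounded on $\{y\geq1\}$, uniformly in $a$.
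\item[(ii)] As $a\to a_e$ these data converge on $\{y\leq1\}$ and on $\{r\geq2\}$.
\item[(iii)] For each $\epsilon>0$ there is $C$ such that, for $a$ close to $a_e$, they are $\epsilon$-close on $\{C\leq y\leq\ell(a)-C\}$ to the constant data given by
$$r=1,\qquad H^2=q,\qquad H^2|F'|^2=4Nq,\qquad f^{-1}\partial_yf=\sqrt{2Nq}.$$
\end{itemize}
\end{lema}
\begin{proof}
The data are built from $r$, $H$, $H|F'|=2q\Omega$ and $f^{-1}\partial_yf$, together with their $y$-derivatives, and $\partial_y=\sqrt G\,\partial_r$. Write $f=w\sqrt G$ with $w=(1+X)^{-1/2}$. Then $\sqrt G\,f^{-1}\partial_yf=w^{-1}(w'G+\frac12wG')$ and
$$f^{-1}\partial_y^2f=w^{-1}(w'G+\tfrac12wG')'$$
are smooth functions of $(r,a)$ up to $a=a_e$. The second equals $2Nq$ at $(1,a_e)$. The function $f/\kappa$ solves this linear equation with initial data $(0,1)$ at $y=0$. This gives (ii), and comparison in the Riccati equation for $f^{-1}\partial_yf$ gives (i). It also gives (iii), because the distance from $r=1+\epsilon'$ to $r=2$ stays bounded for each $\epsilon'>0$.
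\end{proof}

For the rest of this section we multiply the limit metric in (iii) by $4q$. It becomes a circle bundle metric over a product $Z_1\times Z_2$ of K\"ahler--Einstein manifolds of complex dimensions $n_1=1$ and $n_2=N$. Here $Z_2=\CP^N$, and $Z_1$ carries the metric $\dd y^2+e^{2cy}\dd\tau^2$ with $c^2=N/2$. The unit vertical field $e$ satisfies $\dd e^\flat=\la\Phi\cdot,\cdot\ra$, where $\Phi=\Phi_1+\Phi_2$ and $\Phi_i$ is a constant multiple of the complex structure of $Z_i$. The multiple is imaginary for $i=1$. On $TZ_i$ we have
$$E:=-\Phi^2=\varepsilon_i,\qquad\Ric^{Z_i}=\tfrac12\varepsilon_i,\qquad\text{where}\quad\varepsilon_1=-N,\quad\varepsilon_2=1 .$$
In particular $\tr E=0$.

\subsection{The components of $\Delta_L$}
Write an $e$-invariant symmetric tensor as $h=S+\alpha\odot e+\phi\,e\otimes e$, where $S,\alpha,\phi$ live on $Z_1\times Z_2$ and $v\odot w=v\otimes w+w\otimes v$. We view $S$ as an endomorphism. Below $\nabla$ and $\Delta$ are the connection and the Lichnerowicz Laplacian of the base, $\{e_l\}$ is an orthonormal frame of the base, and $\dv S=\sum_l(\nabla_{e_l}S)e_l$.

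\begin{lema}\label{T}
We have $\Delta_L=\Delta+T$, where
$$T\begin{pmatrix}S\\ \alpha\\ \phi\end{pmatrix}=
\begin{pmatrix}-\Phi S\Phi-\phi E-\sum_l\Phi e_l\odot\nabla_{e_l}\alpha\\
E\alpha-\Phi\nabla\phi+\dv(S\Phi)\\
-\la E,S\ra+2\sum_l\la\Phi e_l,\nabla_{e_l}\alpha\ra\end{pmatrix}.$$
\end{lema}
\begin{proof}
The covariant derivative of $h$ in the direction of $e$ is $\frac12([\Phi,S],\Phi\alpha,0)$. In a horizontal direction $v$ it is
$$\nabla_v(S,\alpha,\phi)+\tfrac12\big(\Phi v\odot\alpha,\ \phi\,\Phi v-S\Phi v,\ -2\la\Phi v,\alpha\ra\big).$$
As $\Phi$ is parallel and $\tr E=0$, the connection Laplacian of the total space is that of the base, plus the first order terms in $T$, plus
$$\big(\tfrac12(ES+SE+\Phi S\Phi-\phi E),\ E\alpha,\ -\tfrac12\la E,S\ra\big).$$
O'Neill's formulas give
$$\mathring Rh=\big(\mathring R^{Z_1\times Z_2}S+\tfrac34\Phi S\Phi+\tfrac14\phi E,\ -\tfrac14E\alpha,\ \tfrac14\la E,S\ra\big).$$
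The claim follows since the base has Ricci tensor $\frac12E$.
\end{proof}

\subsection{The blocks}\label{bl}
Fix a frequency $s\in\R$ and put $u=e^{(-c/2+\ii s)y}$. Then $\Delta u=\nu_1u$ with
$$\nu_1=\tfrac N8+s^2 .$$
We consider the complex tensors $h$ whose frame components are $u$ times eigentensors on $Z_2$, for an eigenvalue $\nu_2=\sigma$ of its Lichnerowicz Laplacian. The fields $\nabla u,\Phi\nabla u$ span $TZ_1\otimes\C$, and the trace free part of $\Hess u$ is nowhere zero. So all these tensors are obtained from $u$ and the eigentensors by covariant differentiation and parallel bundle maps. As the base is locally symmetric, $\Delta$ acts on them as the scalar
$$L:=\nu_1+\sigma>0.$$

The eigentensors on $Z_2$ of degree at most two split orthogonally into three types.
\begin{itemize}
\item \emph{Scalar type.} These are generated by a function $Y\in\cH_k$, and $\sigma=k(k+N)/q$.
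\item \emph{Vector type.} These are generated by a divergence free complex vector field $V$ with $\Phi V=\pm\ii V$.
\item \emph{Tensor type.} These are the trace free symmetric tensors whose Hermitian and anti-Hermitian parts are both divergence free.
\end{itemize}
A superscript $+$ or $-$ will denote the part of a symmetric tensor on $Z_i$ which commutes or anticommutes with $\Phi_i$.

\begin{lema}\label{vt}
The operator $L+T$ preserves the blocks of vector and tensor type, and is invertible on them.
\end{lema}
\begin{proof}
On a tensor $uS^\pm$ of tensor type $L+T=L\pm1$. On anti-Hermitian tensors of a K\"ahler--Einstein manifold the Lichnerowicz Laplacian is at least twice the Einstein constant \cite[Section 12.H]{Be}. There $\sigma\geq1$, so $L\pm1>0$ in both cases.

Next let $\Phi V=\ii V$; the other sign is analogous. The tensor $S=\sum_le_l\odot\nabla_{e_l}V$ satisfies $\dv S^+=-\frac\sigma2V$ and $\dv S^-=(1-\frac\sigma2)V$. Put $S'=\nabla u\odot V$ and $S''=\Phi\nabla u\odot V$. Lemma \ref{T} gives
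\begin{gather*}
T(uV)=uV+\ii uS^+-\ii uS^--S'',\\
T(uS^+)=uS^+-\ii\tfrac\sigma2uV,\qquad T(uS^-)=-uS^-+\ii(\tfrac\sigma2-1)uV,\\
TS'=\ii S'',\qquad TS''=\ii NS'+N\nu_1uV .
\end{gather*}
With $\nu_1=L-\sigma$, the resulting $5\times5$ matrix of $L+T$ has determinant
$$L\big((L^2+L-\sigma)(L^2+N)+N\nu_1(L^2-1)\big)=L^3\big((L+1)(L+N)-q\sigma\big).$$
This is positive since $L>\sigma\geq0$. So $L+T$ maps the block onto itself, even if the five generators are dependent.
\end{proof}

\begin{pro}\label{scalar}
The operator $L+T$ preserves the block generated by $0\neq Y\in\cH_k$.
\begin{itemize}
\item[(i)] For $k\leq1$ it is invertible on this block.
\item[(ii)] For $k\geq2$ the block has dimension $16$, and on it
$$\det(L+T)=L^7(L+N)(L-k)^3(L+N+k)^3(L+2N+2k+1)(L-2k+1).$$
All factors but the last are positive, and
$$L-2k+1=s^2-s_k^2,\qquad s_k^2:=\frac{(k-1)(N+1-k)}{q}-\frac N8 .$$
\end{itemize}
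In particular the block has a kernel at some frequency $s>0$ if and only if $k\in I_N$.
\end{pro}
\begin{proof}
Put $P=uY$ and $i'=3-i$. Let $\beta_i$ be the gradient of $P$ along $Z_i$. Split $\Hess P=\sum_i(S_i^++S_i^-)+S_0$, where $S_0$ is the mixed part. The K\"ahler and Bochner identities give
$$\dv S_i^+=-\tfrac12\nu_i\beta_i,\qquad\dv S_i^-=\tfrac12(\varepsilon_i-\nu_i)\beta_i .$$
We abbreviate $p_i=\varepsilon_i\nu_i$ and $d=L^2-\varepsilon_1\varepsilon_2=L^2+N$, and set
\begin{align*}
\pi_1&=L(L+N)-q\sigma=(L-k)(L+N+k),\\
\pi_2&=(L+1)(L+2N+1)-4q\sigma=(L-2k+1)(L+2N+2k+1).
\end{align*}
The block is the sum of two invariant subspaces.

\emph{The first subspace.} It is spanned by $\beta_i$, $R_i=\Phi S_i^-$ and $R_i'=[\Phi_i,S_0]$, where $i=1,2$. By Lemma \ref{T}
\begin{gather*}
T\beta_i=\varepsilon_i\beta_i-2R_i-R'_{i'},\qquad TR_i=-\varepsilon_iR_i+\tfrac12(\varepsilon_i^2-p_i)\beta_i,\\
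TR_i'=-\varepsilon_iR'_{i'}-p_i\beta_{i'}.
\end{gather*}
Eliminating $R_i$ and $R_i'$ gives the determinant
$$d\prod_i(L^2-p_i)-L\sum_ip_i(L^2-p_i)(L-\varepsilon_{i'})+\prod_ip_i(L-\varepsilon_i).$$
As $\varepsilon_2p_1+\varepsilon_1p_2=\varepsilon_1\varepsilon_2L$, this equals $L^2(L^2-p_1-p_2)^2=L^2\pi_1^2$.

\emph{The second subspace.} It is spanned by the function $P$, the vector fields $\alpha_i=\Phi\beta_i$, and the tensors $P_i=P\id_{TZ_i}$, $S_i^\pm$, $S_0$ and $S_0'=-\Phi S_0\Phi$. Here
\begin{align*}
TP&=-\varepsilon_1P_1-\varepsilon_2P_2-\alpha_1-\alpha_2,\\
T\alpha_i&=\varepsilon_i\alpha_i-2\varepsilon_i(S_i^+-S_i^-)-S_0'-2p_iP,\\
TP_i&=\varepsilon_iP_i+\alpha_i-2n_i\varepsilon_iP,\\
TS_i^+&=\varepsilon_iS_i^+-\tfrac12\nu_i\alpha_i+p_iP,\\
TS_i^-&=-\varepsilon_iS_i^-+\tfrac12(\nu_i-\varepsilon_i)\alpha_i,\\
TS_0&=S_0',\qquad TS_0'=\varepsilon_1\varepsilon_2S_0-p_2\alpha_1-p_1\alpha_2 .
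\end{align*}
For the moment treat these eleven generators as independent, and $L,\sigma$ as indeterminates. The diagonal block of $L+T$ on the eight tensors has determinant
\begin{equation}\label{eight}
(L-N)^2(L+N)(L+1)^2(L-1)\,d .
\end{equation}
Using $n_1\varepsilon_1+n_2\varepsilon_2=0$, its Schur complement on $\alpha_1,\alpha_2,P$ is $L\,\mathsf R$, where
$$\mathsf R=\begin{pmatrix}A_1-p_2/d&-p_2/d&-c_1\\-p_1/d&A_2-p_1/d&-c_2\\-2p_1c_1&-2p_2c_2&A_3\end{pmatrix},$$
$$c_i=\frac1{L+\varepsilon_i},\qquad A_i=\frac{L^2+\varepsilon_iL-2p_i}{L^2-\varepsilon_i^2}\quad(i=1,2),\qquad A_3=1+2N(c_2-c_1).$$
Expansion gives
$$d\det\mathsf R=A_3(dA_1A_2-A_1p_1-A_2p_2)-2d(p_1c_1^2A_2+p_2c_2^2A_1)+2(p_1c_1-p_2c_2)^2.$$
Since $p_1=-N(L-\sigma)$ and $p_2=\sigma$, this is a quadratic polynomial in $\sigma$. Put $\Lambda=L^2c_1c_2^2/(L-1)$. The leading coefficient is $4q^2\Lambda$, and the value at $\sigma=0$ is $\Lambda L(L+N)(L+1)(L+2N+1)$. At $\sigma=L(L+N)/q$ we have, with $z=(N-1)L/q$,
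$$A_1=-zc_1,\quad A_2=zc_2,\quad p_1c_1-p_2c_2=zc_1c_2d,$$
so the polynomial vanishes there. These three facts show that $d\det\mathsf R=\Lambda\pi_1\pi_2$. By \eqref{eight} the $11\times11$ determinant is $L^5(L-N)(L+N)\pi_1\pi_2$.

As $Z_1$ is a surface there is one relation, $S_1^++\frac12\nu_1P_1=0$. Its left hand side is a formal eigenvector of $L+T$ with eigenvalue $L-N$. On the ten dimensional quotient the determinant is therefore $L^5(L+N)\pi_1\pi_2$.

\emph{Conclusion.} Let $Y$ have unit $L^2$-norm. On $Z_2$ the tensors
\begin{equation}\label{basis}
Y,\quad\nabla Y,\quad\Phi\nabla Y,\quad Y\id,\quad(\Hess Y)^+_0,\quad(\Hess Y)^-,\quad\Phi(\Hess Y)^-
\end{equation}
are orthogonal, the subscript denoting the trace free part. Their squared norms are $1$, $\sigma$, $\sigma$, $2N$, $\frac{N-1}{2N}\sigma^2$ and twice the value $\frac12\sigma(\sigma-1)$. For $k\geq2$ we have $\sigma>1$, so there are no further relations, and the formula in (ii) follows. Moreover $L-k=\nu_1+k(k-1)/q>0$. For $k\leq1$ the $16\times16$ matrix is invertible, since $s_k^2<0$. The block is then a quotient of the space on which this matrix acts, which proves (i).
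\end{proof}

\section{Growth of the index}\label{index}
\subsection{The relative Morse index}
Let $\sH=\sH_+\oplus\sH_-$ be a real Hilbert space. Consider a quadratic form $Q$ which is a compact perturbation of $Q_+\oplus(-Q_-)$, with $Q_\pm$ bounded and coercive. Choose a closed subspace $\sH_0\subseteq\sH_-$ of finite codimension on which $-Q$ is coercive. On its $Q$-orthogonal complement $Q$ is a compact perturbation of a coercive form, so it has a finite Morse index $n_-$. The \emph{relative Morse index}
$$\ind Q:=n_-(Q|_{\sH_0^\perp})-\dim(\sH_-/\sH_0)$$
does not depend on $\sH_0$. It inherits the following properties from the ordinary Morse index, see \cite[Chapter 2]{Ab}.
\begin{itemize}
\item[(a)] It is additive on orthogonal sums compatible with the splitting. It vanishes if $\pm Q$ is coercive on $\sH_\pm$.
\item[(b)] Restriction to a closed subspace $\sH_+'\oplus\sH_-'$ of codimension $l$ changes it by at most $l$.
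\item[(c)] Let $\sH'$ be a closed complement of $\ker Q$ and let $Q'$ be close to $Q$. Denote by $Q'_{red}$ the restriction of $Q'$ to the $Q'$-orthogonal complement of $\sH'$. Then $\ind Q'=\ind Q+n_-(Q'_{red})$.
\end{itemize}
By (c) the index is bounded on compact families, and locally constant on non-degenerate forms.

From now on $\Gamma$ is as in Theorem \ref{main3}. Let $\sH$ be the completion of the compactly supported, $\Gamma$-invariant, admissible symmetric tensors in the norm $\|\nabla^0h\|_{L^2}$. Split it according to $h=h_++\ii h_-$ and put
$$Q_a(h)=\int_M\la\Delta_Lh,h\ra .$$
By Hardy's inequality and the proof of Lemma \ref{fred}, $Q_a$ is a compact perturbation of $\|\nabla^0h_+\|^2-\|\nabla^0h_-\|^2$. It depends continuously on $a\in[0,a_e)$. By elliptic regularity its kernel is $(\ker\Delta_L)^\Gamma$.

\subsection{Reduction to finitely many blocks}
The Casimir operator of $SU(q)$ commutes with $\Delta_L$. Suitably normalised, it acts on tensors over $\CP^N$ as the Lichnerowicz Laplacian.

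\begin{lema}\label{high}
There is $\sigma_0$, independent of $a$, such that $Q_a$ has index zero on the sum of the Casimir eigenspaces with eigenvalue larger than $\sigma_0$.
\end{lema}
\begin{proof}
In directions tangent to $\CP^N$ the operator $r\nabla^0$ differs from the connection of $\CP^N$ by a uniformly bounded term. On the given subspace we therefore have $\|\nabla^0h\|^2\geq(C^{-1}\sigma_0-C)\|r^{-1}h\|^2$. By \eqref{flux} and Lemma \ref{throat}(i), the lower order terms in $Q_a$ are bounded by $C\|r^{-1}h\|(\|\nabla^0h\|+\|r^{-1}h\|)$. Here $C$ is independent of $a$. For large $\sigma_0$ property (a) applies.
\end{proof}

We take $\sigma_0$ larger than the eigenvalues of all $\cH_k$ with $k\in I_N$. The remaining tensors are functions of $y$ with values in a fixed finite dimensional space $\sV=\sV_+\oplus\sV_-$. Multiply them by the square root of the volume density. On tensors supported in $\{y\geq1\}$ the form then reads
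$$Q_a(h)=\int\big(\la h',h'\ra+\la B_1h',h\ra+\la B_0h,h\ra\big)\dd y .$$
In the throat the matrices $B_0,B_1$ approach constants, in the sense of Lemma \ref{throat}(iii). We measure lengths in the normalisation of section \ref{blocks}. Let $Q_\infty$ be the form with these constant coefficients. Let $Q^s$ be the Hermitian form on $\sV\otimes\C$ obtained by inserting $e^{\ii sy}$ in it. It represents the operator $L+T$ of section \ref{bl} with respect to the Hermitian extension of \eqref{sign}.

\begin{lema}\label{symbol}
There is a sign $\epsilon_N=\pm1$ such that, for all but finitely many $s\in\R$,
$$n_-(Q^s)-\dim\sV_-=\epsilon_N\sum_{k\in I_N\cap\mathbb Z,\ s_k>|s|}\dim\cH_k^\Gamma .$$
\end{lema}
\begin{proof}
The left hand side is even in $s$ and vanishes for large $s$. By Lemma \ref{vt} and Proposition \ref{scalar} it can change on $s>0$ only at the points $s_k$ with $k\in I_N$, and only in the blocks generated by $\cH_k^\Gamma$. An orthonormal basis of $\cH_k^\Gamma$ gives mutually orthogonal, isomorphic blocks. In each of them the determinant has a simple zero at $s_k$. So $n_-$ jumps there by $\pm1$, and we must show that the sign does not depend on $k$.

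Use the basis of the block formed from \eqref{basis} and the orthonormal frame of $TZ_1\oplus\R e$. In this basis $Q^s$ is a matrix with entries polynomial in $(s,\sigma)$. It is Hermitian for infinitely many values of $\sigma$, hence for all real values. It is the product of the matrix of $L+T$ with a diagonal Gram matrix, which is invertible for $\sigma>1$. The formula in Proposition \ref{scalar}(ii) is a polynomial identity. So for every \emph{real} $k\in I_N$ the matrix is degenerate on $s\geq0$ exactly at $s=s_k$. The sets $\{0\leq s<s_k\}$ and $\{s>s_k\}$ in $I_N\times[0,\infty)$ are connected. Thus $n_-$ is constant on each of them.
\end{proof}

\subsection{Jumps of the index}
\begin{teo}\label{growth}
We have
$$\lim_{a\to a_e}\frac{\ind Q_a}{\ell(a)}=\iota:=\frac{\epsilon_N}{\pi}\sum_{k\in I_N\cap\mathbb Z}s_k\dim\cH_k^\Gamma\neq0 .$$
\end{teo}
\begin{proof}
By Lemma \ref{high} we may work with $\sV$-valued functions. Fix a length $l\geq1$. On $l$-periodic functions $Q_\infty$ is diagonalised by Fourier series. By Lemma \ref{symbol} its index there is
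$$\sum_{s\in(2\pi/l)\mathbb Z}\big(n_-(Q^s)-\dim\sV_-\big)=\iota l+O(1),$$
with an error bounded independently of $l$. By (b) the same formula holds with Dirichlet conditions on an interval of length $l$. The Dirichlet problem has nullity at most $\dim\sV$. So by (c) the formula persists for coefficients which are sufficiently close, depending on $l$, to those of $Q_\infty$.

Cut $[1,\ell(a)]$ into intervals of length $l$ and one interval of length between $l$ and $2l$. Impose Dirichlet conditions at all cut points, including $1$ and $\ell(a)$. By (b) this changes $\ind Q_a$ by $O(1+\ell(a)/l)$, and the form becomes an orthogonal sum. By Lemma \ref{throat}(iii), all but a bounded number of the intervals contribute $\iota l+O(1)$ when $a$ is close to $a_e$. The other intervals and the two end pieces $\{y\leq1\}$, $\{r\geq2\}$ contribute a bounded amount, by Lemma \ref{throat}(i),(ii) and (c). Hence
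$$|\ind Q_a-\iota\,\ell(a)|\leq C\,\ell(a)/l+C_l,$$
with $C$ independent of $l$. Divide by $\ell(a)$, let $a\to a_e$ and then let $l\to\infty$.
\end{proof}

\begin{coro}\label{jumps}
The set of $a\in[0,a_e)$ for which $Q_a$ is degenerate is closed and discrete. It contains a sequence $0<a_j\nearrow a_e$ such that $\ind Q_a$ takes different values on the two sides of $a_j$.
\end{coro}
\begin{proof}
The first claim follows from Lemma \ref{fred}, Proposition \ref{static} and the analytic Fredholm theorem. The index is locally constant off this set, and it is unbounded as $a\to a_e$ by Theorem \ref{growth}.
\end{proof}

\section{The non-linear problem}\label{bif}
In this section $a_*$ is one of the values $a_j$ from Corollary \ref{jumps}. We consider $a$ close to $a_*$ and $\Gamma$-invariant tensors $h$ which are small in $C^{3,\alpha}_\delta$.

\subsection{The gauge fixed action}
Let $\mathbf E(g)$ be the Einstein tensor of $g$, viewed as a contravariant tensor density. Define
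$$\mathcal S_a(h)=\int_0^1\!\!\int_M\mathbf E(g_a+th)\cdot h\;\dd t+\frac12\int_M\la\sB h,\sB h\ra,$$
where $\sB$ is the Bianchi operator of $g_a$. The integrands are admissible, hence real. They are $O(r^{-2\delta-2})$, hence integrable. The function $\mathcal S_a(h)$ is analytic in $(a,h)$.

\begin{lema}\label{action}
\begin{itemize}
\item[(i)] The tensor $h=0$ is a critical point of $\mathcal S_a$, with Hessian
$$\tfrac12\int_M\la\Delta_Lh,h-\tfrac12(\tr h)g_a\ra .$$
\item[(ii)] Every small critical point satisfies $\sB h=0$ and $\Ric^{g_a+h}=0$.
\end{itemize}
\end{lema}
\begin{proof}
Up to sign $\mathbf E$ is the Euler--Lagrange expression of the Einstein--Hilbert action, so its linearisation at any metric is formally symmetric. The boundary terms are $O(r^{2N-2\delta})$ and disappear. The Euler--Lagrange equation of $\mathcal S_a$ is therefore
\begin{equation}\label{EL}
\mathbf E(g_a+h)+\sB^\star\sB h=0,
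\end{equation}
where the second term is turned into a density by $g_a$. Part (i) follows from \eqref{comm}.

For (ii) take the divergence of \eqref{EL} with respect to $g_a+h$. The first term drops out by the Bianchi identity. What remains is a linear equation for $\sB h\in C^{2,\alpha}_{\delta+1}$, whose operator is close to a non-zero multiple of $\Delta$. By Proposition \ref{forms} we get $\sB h=0$, and then $\mathbf E(g_a+h)=0$.
\end{proof}

\begin{pro}\label{curve}
There is an analytic curve $\epsilon\mapsto(a(\epsilon),h(\epsilon))$ of solutions of \eqref{EL}, starting at $(a_*,0)$, with $h(\epsilon)\neq0$ for $\epsilon>0$.
\end{pro}
\begin{proof}
The space $\mathsf K=\ker Q_{a_*}$ is finite dimensional, and consists of trace free tensors by Corollary \ref{gauge}. Choose a space $\mathsf K'$ of smooth, compactly supported, trace free, $\Gamma$-invariant admissible tensor densities which is dual to $\mathsf K$. Let $\sH'$ be its annihilator in $\sH$.

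By Lemma \ref{fred} and the implicit function theorem, for small $v\in\mathsf K$ there is a unique small $w(a,v)\in\sH'\cap C^{3,\alpha}_\delta$ such that \eqref{EL} holds modulo $\mathsf K'$ for $h=v+w(a,v)$. The map $w$ is analytic and $w(a,0)=0$. Small solutions of \eqref{EL} correspond to critical points of the analytic function
$$\Psi_a(v)=\mathcal S_a(v+w(a,v))$$
on $\mathsf K$. Pure trace tensors belong to $\sH'$ and decouple from trace free ones. So by Lemma \ref{action}(i) the Hessian of $\Psi_a$ at $0$ is $\frac12(Q_a)_{red}$. By (c) and Corollary \ref{jumps} it is non-degenerate for $a\neq a_*$, and its Morse index differs on the two sides of $a_*$.

We now use the bifurcation theorem for gradient maps \cite{CL}. It states that if the Morse index of a family of critical points changes across an isolated degenerate parameter, then other critical points accumulate there. Thus $(a_*,0)$ lies in the closure of the semianalytic set $\{(a,v):v\neq0,\ \dd\Psi_a(v)=0\}$. The curve selection lemma gives the curve.
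\end{proof}

\subsection{Killing fields}
\begin{pro}\label{killing}
Let $(a,h)$ be a solution of \eqref{EL} close to $(a_*,0)$, and let $\bg$ be the Lorentzian metric corresponding to $g=g_a+h$.
\begin{itemize}
\item[(i)] The Killing algebra of $\bg$ is $\{K\in\R\partial_t\oplus\uu(q):\cL_Kh=0\}$.
\item[(ii)] If $h\neq0$, this algebra does not contain $\su(q)$.
\end{itemize}
\end{pro}
\begin{proof}
(i) First, the Killing algebra of $\bg_{a_*}$ is $\R\partial_t\oplus\uu(q)$. Indeed, the Kretschmann scalar is a non-constant analytic function of $r$, so a Killing field preserves $r$. It extends to the bifurcation sphere by Killing transport, and is tangent to it. As $a_*>0$ this sphere carries a Berger metric which is not round, and whose Killing algebra is $\uu(q)$. Finally, a Killing field vanishing on the bifurcation sphere is a multiple of the horizon generator.

It follows that all Killing fields of $\bg$ commute with $\xi$ if $(a,h)$ is close enough to $(a_*,0)$. Otherwise there would be a sequence of solutions tending to $(a_*,0)$, each with a non-zero Killing field whose average over the flow of $\xi$ is zero. Normalise the $1$-jets of these fields at a point. By Killing transport a subsequence converges to a non-zero Killing field of $\bg_{a_*}$ with average zero, and there is no such field.

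Now let $K$ be a Killing field of $\bg$. The field $K_0$ from Lemma \ref{vf}(i) commutes with $\xi$, so it lies in $\R\partial_t\oplus\uu(q)$. The Killing field $[\partial_t,K]$ is asymptotic to $[\partial_t,K_0]=0$, so it vanishes. By Lemma \ref{vf}(ii) we have $K_1=K-K_0\in C^{2,\alpha}_{\delta-1}$. Since $K_0$ preserves $g_a$,
$$\sB(\cL_{K_1}g)=-\sB(\cL_{K_0}h)=-\cL_{K_0}\sB h=0 .$$
The operator $K_1\mapsto\sB(\cL_{K_1}g)$ is close to $\Delta$, hence injective by Proposition \ref{forms}. Thus $K=K_0$ and $\cL_Kh=0$. The converse inclusion is clear.

(ii) By Proposition \ref{inv} and the implicit function theorem, $h=0$ is the only small $U(q)$-invariant solution of \eqref{EL}.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
For each $a_j$ in Corollary \ref{jumps} take a short initial piece of the curve in Proposition \ref{curve}. By Lemmas \ref{action}(ii) and \ref{bh} it consists of regular black holes, which proves (i). By Proposition \ref{killing} their Killing algebras have the form stated in (ii), with $\mathfrak s$ the stabiliser of $h(\epsilon)$ in $\su(q)$. As $h(\epsilon)$ is $\Gamma$-invariant, $\mathfrak s$ is $\Gamma$-invariant and contains the Lie algebra of $\Gamma$. \qed

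\section{The symmetry groups}\label{groups}
\subsection{Invariant eigenfunctions}
The interval $I_N$ has centre $1+\frac N2$ and length $\sqrt{N(N-1)/2}$. In particular
\begin{equation}\label{mult}
\begin{split}
&I_N\ \text{contains a multiple of $2$ for all }N\geq2,\\
&I_N\ \text{contains a multiple of $3$ for all }N\geq3 .
\end{split}
\end{equation}
Indeed $2\in I_2\cap I_3$ and $3\in I_3\cap I_4$, while the length exceeds $2$ for $N\geq4$ and exceeds $3$ for $N\geq5$.

\begin{lema}\label{harm}
Let $\Gamma\subseteq PU(q)$ be a closed subgroup.
\begin{itemize}
\item[(i)] If $\cH_k^\Gamma\neq0$ then $\cH_{jk}^\Gamma\neq0$ for all $j\geq1$.
\item[(ii)] Let $\mathcal P\subset\CP^N$ be finite and $\Gamma$-invariant, and let $z_0\in\mathcal P$. Represent points by unit vectors. Assume that the average of $|\la z,z_0\ra|^{2j}$ over $z\in\mathcal P$ equals $\binom{N+j}{j}^{-1}$ for $j<k$, but not for $j=k$. Then $\cH_k^\Gamma\neq0$.
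\end{itemize}
\end{lema}
\begin{proof}
(i) The space $\cH_k\otimes\C$ is the part of bidegree $(k,k)$ of the ring $\C[z,\bar z]/(|z|^2)$. This ring has no zero divisors, so the powers of a non-zero invariant are non-zero.

(ii) The number $\binom{N+j}{j}^{-1}$ is the mean of $|\la\cdot,z_0\ra|^{2j}$ over $\CP^N$. The zonal function in $\cH_k$ is $Z_k(|\la\cdot,z_0\ra|^2)$ for a polynomial $Z_k$ of degree $k$, and it has mean zero. So the invariant eigenfunction $\sum_{z\in\mathcal P}Z_k(|\la\cdot,z\ra|^2)$ does not vanish at $z_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
We use the Clifford groups and the mutually unbiased bases familiar from the theory of designs \cite{GAE,WF}. Identify $\C^q$ with the functions on the field $\F_q$, and fix a non-trivial additive character $\chi$. For $v=(v_1,v_2)\in\F_q^2$ put
$$(W_v\psi)(x)=\chi(v_2x)\,\psi(x+v_1).$$
These unitary operators form an orthogonal basis of $\mathrm{End}(\C^q)$, and they are trace free for $v\neq0$. The product $W_vW_{v'}$ is a multiple of $W_{v+v'}$, and
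$$W_vW_{v'}=\chi(\det(v,v'))\,W_{v'}W_v .$$
By the Stone--von Neumann theorem, for every $A\in SL_2(\F_q)$ there is $U\in PU(q)$ with $UW_vU^{-1}\in\C W_{Av}$ for all $v$. Given a subgroup $\Sigma\subseteq SL_2(\F_q)$, let $\Gamma_\Sigma$ be the group of all such $U$ with $A\in\Sigma$. It is an extension of $\Sigma$ by $\F_q^2$, hence finite.

The group $\F_q^2$ acts on the lines $\C W_v$ by distinct characters. Hence a $\Gamma_\Sigma$-invariant subspace of $\mathfrak{sl}(q,\C)$ is spanned by the $W_v$ with $v$ in a union of non-zero $\Sigma$-orbits.

For each of the $q+1$ lines in $\F_q^2$, the corresponding operators $W_v$ span a maximal commutative subalgebra. It determines an orthonormal basis of $\C^q$, up to phases. The trace free parts of two such subalgebras are orthogonal, so $|\la z,z'\ra|^2=1/q$ for vectors from different bases. The group $\Gamma_\Sigma$ permutes the bases as $\Sigma$ permutes the lines.

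\emph{The case $q\geq4$.} Take $\Sigma=SL_2(\F_q)$ and $\Gamma=\Gamma_\Sigma$. There is one non-zero orbit, so $\Gamma$ acts irreducibly on $\su(q)$. Let $\mathcal P$ be the union of all the bases. It has $q(q+1)$ points, and
$$\sum_{z\in\mathcal P}|\la z,z_0\ra|^{2j}=1+q^{2-j}\qquad(j\geq1).$$
For $j=1,2,3$ the number $q(q+1)\binom{N+j}{j}^{-1}$ equals $q+1$, $2$ and $6/(q+2)$. There is agreement for $j=1,2$ but not for $j=3$. So $\cH_3^\Gamma\neq0$ by Lemma \ref{harm}(ii). By \eqref{mult} and Lemma \ref{harm}(i) we get $\cH_k^\Gamma\neq0$ for some $k\in I_N$.

\emph{The case $q=3$.} Let $\Sigma$ be generated by $(v_1,v_2)\mapsto(-v_2,v_1)$, and put $\Gamma=\Gamma_\Sigma$. The non-zero orbits are $\{(\pm1,0),(0,\pm1)\}$ and $\{(\pm1,\pm1)\}$. Neither spans a subalgebra, since $[W_{(1,0)},W_{(0,1)}]$ is a non-zero multiple of $W_{(1,1)}$ and $[W_{(1,1)},W_{(1,-1)}]$ is a non-zero multiple of $W_{(-1,0)}$. Let $\mathcal P$ be the union of the two bases attached to the coordinate axes. The averages in Lemma \ref{harm}(ii) are $\frac13$ for $j=1$ and $\frac29\neq\frac16$ for $j=2$. So $\cH_2^\Gamma\neq0$, and $2\in I_2$.

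In both cases Theorem \ref{main3} applies, and the only proper $\Gamma$-invariant subalgebra of $\su(q)$ is zero. The resulting black holes have Killing algebra $\R\partial_t\oplus\R\xi$. \qed

\subsection{Proof of Theorem \ref{main2}}
Let $q\geq3$ be arbitrary, and let $\Gamma$ be the normaliser of the diagonal torus in $PU(q)$. We have $\cH_1^\Gamma=0$. The invariant function $\sum_l|z_l|^4$ lies in $\cH_0\oplus\cH_1\oplus\cH_2$ and is not constant, so $\cH_2^\Gamma\neq0$. By \eqref{mult} and Lemma \ref{harm}(i), Theorem \ref{main3} applies. The Weyl group is transitive on the roots, so $\mathfrak s$ is the diagonal subalgebra. The black holes obtained therefore have abelian Killing algebra $\R\partial_t\oplus\uu(1)^q$.

Suppose that one of them is a Myers--Perry metric. Up to sign, the rotations of the $q$ coordinate lines of $\C^q$ are the only Killing fields of minimal period $2\pi$ whose zero set has codimension two. So their Komar integrals are the $q$ angular momenta of the Myers--Perry metric. These are all equal, because $\Gamma$ permutes the rotations by isometries. But a Myers--Perry metric with equal angular momenta is invariant under $U(q)$, a contradiction. \qed

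\end{document}
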